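\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\RM}{\mathbb{R}}
\newcommand{\ZM}{\mathbb{Z}}
\newcommand{\DM}{\mathbb{D}}
\newcommand{\hg}{\mathfrak{h}}
\newcommand{\BC}{\mathcal{B}}
\newcommand{\PC}{\mathcal{P}}
\newcommand{\HR}{\mathrm{HR}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\uH}{\underline{H}}
\newcommand{\ov}{\overline}
\newcommand{\ot}{\otimes}
\newcommand{\bs}{\backslash}
\newcommand{\simto}{\stackrel{\sim}{\to}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title[Relative hard Lefschetz for iterated products]{Relative hard Lefschetz for iterated products\\ of regular and singular Soergel bimodules}
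\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Elias and Williamson that relative hard Lefschetz and the relative Hodge-Riemann relations hold for a tensor product of any number of indecomposable Soergel bimodules. The theorem extends to singular Soergel bimodules, holds in mixed form, and has a global counterpart. We deduce that the structure constants of the Schur algebroid of any Coxeter group are unimodal.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a Coxeter system $(W,S)$, and let $\{\uH_x\}$ be the Kazhdan-Lusztig basis of its Hecke algebra. Define $\mu_{x,y}^z\in\ZM[v^{\pm1}]$ by $\uH_x\uH_y=\sum_z\mu_{x,y}^z\uH_z$. Elias and Williamson have shown that these Laurent polynomials have non-negative coefficients \cite{EW14}, and that they are \emph{unimodal} \cite{EW21}, meaning that they are sums of quantum numbers $[k]=v^{1-k}+v^{3-k}+\dots+v^{k-1}$.

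Both results come from the Hodge theory of Soergel bimodules. These are graded bimodules over the ring $R$ of polynomial functions on a real reflection representation $\hg$ of $W$. Up to shift there is one indecomposable Soergel bimodule $B_x$ for each $x\in W$, and $\mu_{x,y}^z$ counts the shifts of $B_z$ in $B_x\ot_RB_y$. The summands $B_z(-i)$ of a Soergel bimodule $B$ are collected in a canonical subquotient, the perverse cohomology $H^i(B)$. The main theorem of \cite{EW21} says that a dominant regular weight, acting in the middle of $B_x\ot_RB_y$, satisfies hard Lefschetz and the Hodge-Riemann relations on perverse cohomology.

When a flag variety is available, this is a statement about the convolution morphism of two Schubert varieties. The geometric theorems \cite{BBD,dCM05} apply equally well to a convolution of many Schubert varieties, and Elias and Williamson conjectured that their theorem also holds for any number of factors \cite[\S3.2]{EW21}. Their argument covers $B_x\ot_RB_y$ and $B_x\ot_RB_s\ot_RB_y$ with $s\in S$. It leaves open even the case of Bott-Samelson bimodules, which they single out in \cite[Remark 1.3]{EW21}.

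We prove the conjecture, in the more general of the two forms in which they state it:

\begin{thm}[Relative hard Lefschetz for iterated products]\label{thm:intro}
Let $x_1,\dots,x_m\in W$, and let $\rho_1,\dots,\rho_{m-1}\in\hg^*$ be dominant regular. On $B=B_{x_1}\ot_R\dots\ot_RB_{x_m}$ consider the operator
\[
L(b_1\ot\dots\ot b_m)=\sum_{i=1}^{m-1}b_1\ot\dots\ot b_i\ot\rho_ib_{i+1}\ot\dots\ot b_m .
\]
Then $L^d:H^{-d}(B)\to H^d(B)$ is an isomorphism for all $d\ge0$, and $L$ satisfies the relative Hodge-Riemann relations.
\end{thm}

Our main result, Theorem \ref{thm:main}, goes further in three ways:
\begin{enumerate}
\item (``singular'') the factors may be singular Soergel bimodules \cite{Wil11}, tensored over the invariant rings of arbitrary finite parabolic subgroups;
\item (``mixed'') the power $L^d$ may be replaced by a product $L_1\cdots L_d$ of different operators of the above kind;
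\item (``global'') if a dominant regular weight acting on the left is added to $L$, the same conclusions hold for the graded vector space $B\ot_R\RM$.
\end{enumerate}
For one factor, (3) is proved in \cite{EW14}, and its singular version is due to Patimo \cite{Pat}. For $x_i\in S$, (3) gives the Hodge-Riemann relations for the Bott-Samelson ring of an arbitrary word, reduced or not. To our knowledge (1) is new for general Coxeter groups even when $m=2$, where it sharpens the unimodality theorem:

\begin{cor}\label{cor:unimodal}
Let $I\subset S$ generate a finite subgroup $W_I$ with longest element $w_I$, and put $\pi_I=\sum_{w\in W_I}v^{\ell(w_I)-2\ell(w)}$. If $xs<x$ and $sy<y$ for all $s\in I$, then $\mu_{x,y}^z/\pi_I$ is unimodal for every $z\in W$.
\end{cor}

These quotients are the structure constants of the Kazhdan-Lusztig basis of the Schur algebroid. We prove the corollary in the last section, together with a log-concavity property of Demazure operators which follows from (2) and (3).

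Let us explain the idea of the proof. The inductive method of \cite{McM,dCM02,EW14} obtains hard Lefschetz on a space $V$ by writing $L=f^*f$, where $f$ maps $V$ to a space on which Hodge-Riemann is known. Maps of bimodules provide such a factorization for a weight in the first or the last gap of a tensor product. The inner gaps are the difficulty. We write $L=\eta+\rho_{m-1}$, use bimodules to factor $\rho_{m-1}$, and factor $\eta$ tautologically through $V/\ker\eta$. This quotient need not come from a Soergel bimodule. However, it depends functorially on the product of the last two factors, and that turns out to be all the induction needs. We therefore prove a theorem about a class of functors which is closed under such quotients (Proposition \ref{prop:add}).

\begin{remark}
Several ingredients are borrowed. The quotient $V/\ker\eta$ is the one in the descent lemma of Cattani, Kaplan and Schmid \cite{CKS}; see \cite{Cat,AHL} for its use in the theory of Lefschetz modules. We need only an elementary case of that lemma. Cattani \cite{Cat} showed that Hodge-Riemann relations on a cone imply their mixed form. Here the mixed form is carried through the induction, in the manner of Timorin \cite{Tim}. Our factorization of $\rho_{m-1}$ is a singular version of \cite[Proposition 7.14]{Wil16}.
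\end{remark}

\begin{remark}
We use Soergel's conjecture and the two-factor theorem of \cite{EW21}, and do not obtain new proofs of them.
\end{remark}

\section{Background}

This section extends the set-up of \cite[\S2]{EW21} to singular bimodules. For Theorem \ref{thm:intro} alone, all the subsets $I,J,K$ may be taken to be empty.

\subsection{Regular and singular Soergel bimodules}

We assume that $S$ is finite and take for $\hg$ the real reflection faithful representation used in \cite{Soe,EW14,EW21}. It has linearly independent roots $\alpha_s\in\hg^*$ and linearly independent coroots $\alpha_s^\vee\in\hg$, with $\alpha_s(\alpha_t^\vee)=-2\cos(\pi/m_{st})$. The ring $R$ is graded with $\hg^*$ in degree $2$, and shifts are given by $M(k)^i=M^{i+k}$.

The letters $I,J,K$ always denote \emph{finitary} subsets of $S$, that is, subsets generating a finite subgroup. The ring $R$ is free over the invariant ring $R^I$ of $W_I$. Put
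\[
C_I:=\{\rho\in\hg^*\mid\rho(\alpha_s^\vee)=0\text{ for }s\in I,\ \rho(\alpha_s^\vee)>0\text{ for }s\notin I\}.
\]
This is a non-empty convex cone, and each of its elements has stabilizer $W_I$ \cite[\S5.13]{Hum}. The cone $C_\emptyset$ consists of the dominant regular weights.

Let ${}^I\BC^J$ be the category of singular Soergel $(R^I,R^J)$-bimodules \cite{Wil11}. Its objects are free of finite rank as right modules. Tensor product over $R^J$, written as juxtaposition, takes ${}^I\BC^J\times{}^J\BC^K$ to ${}^I\BC^K$. Ordinary Soergel bimodules form the category ${}^\emptyset\BC^\emptyset$. We write $Bf$ for $\id_B\ot f$, and $rB$, $Br$, $BrB'$ for multiplication by a polynomial $r$ in the indicated place. Set
\[
\Ind_I:=R(\ell(w_I))\in{}^\emptyset\BC^I,\qquad\Res_I:=R\in{}^I\BC^\emptyset,
\]
and $\widehat B:=\Ind_I\,B\,\Res_J$ for an $(R^I,R^J)$-bimodule $B$.

Let $p_-$ and $p_+$ be the shortest and the longest element of a double coset $p\in W_I\bs W/W_J$. We define
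\[
\ell(p):=\ell(p_+)-\ell(w_I).
\]
If $J=\emptyset$ then $p_+=w_Ip_-$ and $\ell(p)=\ell(p_-)$. By \cite[Theorems 1 and 3]{Wil11}, the indecomposable objects of ${}^I\BC^J$ are the shifts of bimodules $B_p$, one for each double coset, and these can be normalized so that
\begin{equation}\label{eq:hat}
\widehat{B_p}\cong B_{p_+}.
\end{equation}
For example, $\Ind_I\Res_I\cong B_{w_I}$. Thus $R^I\in{}^I\BC^I$ and $\Res_I\in{}^I\BC^\emptyset$ are the bimodules of the identity cosets, which have length $0$.

By Soergel's conjecture \cite[Theorem 1.1]{EW14}, $B_x$ has character $\uH_x$. As a consequence, the spaces of degree zero maps satisfy
\begin{equation}\label{eq:hom}
\Hom(B_p,B_q(k))=\begin{cases}\RM&\text{if $k=0$ and $p=q$,}\\0&\text{if $k<0$, or if $k=0$ and $p\ne q$.}\end{cases}
\end{equation}
For ordinary bimodules see \cite[\S2.2]{EW21}. The singular case follows from \eqref{eq:hat}, because $B\mapsto\widehat B$ is faithful.

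\subsection{Perverse cohomology and multiplicity spaces}

Decompose $B\in{}^I\BC^J$ into indecomposables, and let $\tau_{\le j}B$ be the sum of the summands $B_q(-i)$ with $i\le j$. By \eqref{eq:hom}, a bimodule map $f:B\to B'$ of degree $e$ satisfies
\begin{equation}\label{eq:filt}
f(\tau_{\le j}B)\subset\tau_{\le j+e}B'.
\end{equation}
In particular the filtration is independent of the decomposition. Its subquotients give the perverse cohomology $H^j(B):=(\tau_{\le j}B/\tau_{\le j-1}B)(j)$. Using \eqref{eq:hom} again we have a canonical decomposition
\[
\gr B:=\bigoplus_j\tau_{\le j}B/\tau_{\le j-1}B=\bigoplus_qH_q(B)\ot_\RM B_q .
\]
Here the \emph{multiplicity space} $H_q(B)=\bigoplus_jH^j_q(B)$ is a graded vector space, whose degree $j$ part accounts for the summands $B_q(-j)$. A map $f$ of degree $e$ induces $\gr f=\bigoplus_qH_q(f)\ot\id$, with $H_q(f)$ of degree $e$. Left and right multiplication by polynomials preserve each $\tau_{\le j}B$. Polynomials of positive degree therefore induce zero on multiplicity spaces.

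\subsection{Polarizations}

A \emph{polarized space} is a finite-dimensional graded real vector space $V$ with a non-degenerate symmetric form such that $\langle V^i,V^j\rangle=0$ for $i+j\ne0$. A \emph{polarization} of $B\in{}^I\BC^J$ is a symmetric graded form $B\times B\to R^J$ which satisfies
\[
\langle rb,b'\rangle=\langle b,rb'\rangle,\qquad\langle br',b'\rangle=\langle b,b'\rangle r'\qquad(r\in R^I,\ r'\in R^J),
\]
and which identifies $B$ with the bimodule $\DM B$ of right $R^J$-linear maps $B\to R^J$. It makes $\ov B:=B\ot_{R^J}\RM$ a polarized space. A map $f$ of polarized bimodules or spaces has an adjoint $f^*$ of the same degree.

A product $BB'$ of polarized bimodules is always given the form
\begin{equation}\label{eq:induced}
\langle b_1\ot b_1',b_2\ot b_2'\rangle:=\big\langle\langle b_1,b_2\rangle b_1',b_2'\big\rangle .
\end{equation}
This is a polarization, since the tensor products of dual bases are dual bases. The construction is associative, we have $(f\ot g)^*=f^*\ot g^*$, and multiplication by a polynomial in any position is self-adjoint.

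The bimodule $B_x$ has a polarization, the \emph{intersection form}, such that $\langle b,\gamma^{\ell(x)}b\rangle>0$ for $\gamma\in C_\emptyset$ and $0\neq b\in B_x^{-\ell(x)}$ \cite[\S2.3]{EW21}. It is unique up to a positive scalar, and such scalars will play no role. On $B_s=R\ot_{R^s}R(1)$ we take $\langle f\ot g,f'\ot g'\rangle=\partial_s(ff')gg'$, where $\partial_s(f)=(f-sf)/\alpha_s$. Let $\theta:B_s\to R$ be the multiplication map, which has degree one. The twisted Leibniz rule for $\partial_s$ gives
\begin{equation}\label{eq:theta}
\lambda B_s-B_s(s\lambda)=\lambda(\alpha_s^\vee)\,\theta^*\theta\qquad(\lambda\in\hg^*).
\end{equation}

We polarize $\Res_I$ by $\langle f,g\rangle=fg$. The extension $R^I\subset R$ is Frobenius, with trace the Demazure operator $\partial_{w_I}$ (see \cite[Chapter 24]{EMTW}). We polarize $\Ind_I$ by $\langle f,g\rangle=\partial_I(fg)$, where $\partial_I$ is a scalar multiple of $\partial_{w_I}$ chosen so that $\Ind_I\Res_I\cong B_{w_I}$ receives its intersection form. A polarization of $B$ now induces one of $\widehat B$.

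\begin{lem}
There is a polarization of $B_p$ which induces the intersection form on $\widehat{B_p}\cong B_{p_+}$.
\end{lem}

\begin{proof}
The functor $\DM$ commutes with tensor products, by sending $\phi\ot\psi$ to the map $b\ot b'\mapsto\psi(\phi(b)b')$. It fixes $\Ind_I$, $\Res_J$ and $B_{p_+}$, so $\widehat{\DM B_p}\cong\widehat{B_p}$. As an $(R^I,R^J)$-bimodule, $\widehat M$ is a direct sum of shifts of $M$, and the shifts do not depend on $M$. Hence $B_p\cong\DM B_p$ by the Krull-Schmidt theorem.

An isomorphism gives a non-degenerate pairing on $B_p$. By \eqref{eq:hom} we can rescale it so that it induces the intersection form on $B_{p_+}$. If $\partial_I(f)=1$, pairing $f\ot b\ot1$ with $1\ot b'\ot1$ in the two possible orders gives $\langle b,b'\rangle$ and $\langle b',b\rangle$. So the pairing on $B_p$ is symmetric.
\end{proof}

We call this polarization the intersection form on $B_p$, and use it unless another is specified. On $R^I$ and $\Res_I$ it is given by multiplication.

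\subsection{Forms on multiplicity spaces}

Let $B$ be polarized. Since $\DM(B_q(-j))\cong B_q(j)$, equation \eqref{eq:hom} gives
\begin{equation}\label{eq:isotropic}
\langle\tau_{\le i}B,\tau_{\le j}B\rangle=0\quad\text{if }i+j<0.
\end{equation}
We obtain a form on $\gr B$ by pairing the $j$-th subquotient with the $(-j)$-th, and declaring all other pairs of subquotients orthogonal. It is a polarization, being the associated graded of the isomorphism $B\simto\DM B$. By \eqref{eq:hom} there are unique forms making each $H_q(B)$ a polarized space and $\gr B$ the orthogonal sum of the tensor products $H_q(B)\ot B_q$. It is immediate that $\gr(f^*)=(\gr f)^*$ and $H_q(f^*)=H_q(f)^*$.

Our normalizations are arranged so that there is a natural isometry
\begin{equation}\label{eq:Hhat}
H_q(B)=H_{q_+}(\widehat B).
\end{equation}
For the same reason $B_q\Res_J$ is isometric to $B_{W_Iq_+}\in{}^I\BC^\emptyset$, and
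\begin{equation}\label{eq:Hres}
H_q(B)=H_{W_Iq_+}(B\,\Res_J),\qquad\ell(q)=\ell(W_Iq_+),\qquad\ov B=\ov{B\,\Res_J}.
\end{equation}

\section{Relative hard Lefschetz and Hodge-Riemann}

\subsection{Statement}

Let $C$ be a non-empty convex subset of a finite-dimensional real vector space $A$. We say that $C$ \emph{acts} on a polarized space $V$ if we are given a linear map from $A$ to the self-adjoint operators of degree two on $V$, whose values commute with each other.

The pair $(V,C)$ \emph{satisfies hard Lefschetz} if
\[
L_1\cdots L_d:V^{-d}\to V^d
\]
is an isomorphism for all $d\ge0$ and $L_1,\dots,L_d\in C$. As $\dim V^{-d}=\dim V^d$, injectivity is enough. For $n\in\ZM$, the pair \emph{satisfies $\HR_n$} if it satisfies hard Lefschetz, $V^j=0$ for $j\not\equiv n\pmod 2$, and
\[
(-1)^{(n-d)/2}\langle v,L_1\cdots L_dv\rangle>0
\]
whenever $d\ge0$, $L_0,\dots,L_d\in C$ and $0\ne v\in V^{-d}$ is killed by $L_0L_1\cdots L_d$. If $C=\{L\}$ we write $(V,L)$; these are then the usual hard Lefschetz property and Hodge-Riemann relations.

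Fix $m\ge1$, finitary subsets $I_0,\dots,I_m$ and double cosets $p_i\in W_{I_{i-1}}\bs W/W_{I_i}$. Put
\[
B:=B_{p_1}B_{p_2}\cdots B_{p_m},\qquad n:=\ell(p_1)+\dots+\ell(p_m).
\]
A $W_{I_i}$-invariant weight $\rho_i$ acts on $B$ by multiplication immediately to the left of $B_{p_{i+1}}$. A tuple of such weights acts by the sum of these operators.

\begin{thm}\label{thm:main}
With this notation:
\begin{enumerate}
\item $(H_q(B),\,C_{I_1}\times\dots\times C_{I_{m-1}})$ satisfies $\HR_{n-\ell(q)}$ for all $q\in W_{I_0}\bs W/W_{I_m}$;
\item $(\ov B,\,C_{I_0}\times C_{I_1}\times\dots\times C_{I_{m-1}})$ satisfies $\HR_n$.
\end{enumerate}
\end{thm}

An empty product of cones means $\{0\}$. If all the $I_i$ are empty, the sign in (1) on the primitive part of $H_z^{-d}(B)$ is $(-1)^{(\sum\ell(x_i)-\ell(z)-d)/2}$. This is the sign conjectured in \cite{EW21}, so (1) contains Theorem \ref{thm:intro}.

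\begin{remark}
The hypothesis on the weights in Theorem \ref{thm:intro} cannot be weakened. Take $x_i=x_{i+1}=s$ and all other $x_j$ equal to the identity. By \eqref{eq:theta}, $L$ acts on $H_s(B_sB_s)$ as $\rho_i(\alpha_s^\vee)$ times a fixed operator. Hodge-Riemann on the line $H_s^{-1}(B_sB_s)$ therefore forces $\rho_i(\alpha_s^\vee)>0$.
\end{remark}

\subsection{Base cases}

We start from the following known results. Their parity conditions hold because $B_x$ lives in degrees congruent to $\ell(x)$ modulo $2$.

\begin{thm}[Elias-Williamson]\label{thm:EW}
Let $x,y,z\in W$ and $\gamma\in C_\emptyset$.
\begin{enumerate}
\item $(H_z(B_xB_y),B_x\gamma B_y)$ satisfies $\HR_{\ell(x)+\ell(y)-\ell(z)}$ \cite[Theorem 3.3]{EW21}.
\item $(\ov{B_x},\gamma B_x)$ satisfies $\HR_{\ell(x)}$ \cite[Theorems 1.3 and 1.4]{EW14}.
\end{enumerate}
\end{thm}

Call a polarized bimodule in ${}^I\BC^\emptyset$ \emph{$k$-positive} if it is an orthogonal direct sum of bimodules $B_w$ with $k-\ell(w)\in2\ZM_{\ge0}$, each carrying $(-1)^{(k-\ell(w))/2}$ times its intersection form. The sum may be empty.

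\begin{lem}\label{lem:base}
Let $y\in W_I\bs W$, $s\in S$, $x\in W$ and $\gamma\in C_\emptyset$.
\begin{enumerate}
\item If $y_+s>y_+$, then $B_yB_s$ is $(\ell(y)+1)$-positive, and there is an isometric embedding $B_{ys}\to B_yB_s$.
\item If $y_+s<y_+$, then $B_yB_s\cong B_y(1)\oplus B_y(-1)$, and $B_y\theta$ maps $\tau_{\le-1}(B_yB_s)$ bijectively onto $B_y$.
\item $(H_y(\Res_IB_x),\Res_I\gamma B_x)$ satisfies $\HR_{\ell(x)-\ell(y)}$. If $x=y_-$, this space is a positive definite line in degree zero. Otherwise it vanishes unless $\ell(y)<\ell(x)$.
\end{enumerate}
\end{lem}

\begin{proof}
Applying $B\mapsto\widehat B$ to $B_yB_s$ and $\Res_IB_x$ gives $B_{y_+}B_s$ and $B_{w_I}B_x$. By \eqref{eq:Hhat}, the assertions about forms follow from Theorem \ref{thm:EW}(1), once the multiplicities are known.

The multiplicities are computed in the Hecke algebra. If $ws<w$ then $\uH_w\uH_s=[2]\uH_w$. If $ws>w$ then $\uH_w\uH_s$ is $\uH_{ws}$ plus an integer combination of shorter terms. The product $\uH_{w_I}\uH_x$ involves only terms of length less than $\ell(w_I)+\ell(x)$, apart from a single $\uH_{w_Ix}$ when $x$ is minimal in $W_Ix$.

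It remains to prove the last claim of (2). By \eqref{eq:hom}, the restriction of $B_y\theta$ to $\tau_{\le-1}(B_yB_s)\cong B_y(1)$ is zero or bijective. If it were zero, \eqref{eq:theta} would show that $B_y\gamma B_s$ kills $H_y^{-1}(B_yB_s)$. This contradicts Theorem \ref{thm:EW}(1).
\end{proof}

\subsection{Structure of the proof}\label{sec:structure}

Let $\PC_I$ be the category whose objects are the polarized bimodules in ${}^I\BC^\emptyset$. Its morphisms are all bimodule maps, of any degree; they need not preserve the forms. A \emph{Lefschetz functor} on $\PC_I$ is an $\RM$-linear functor $\Phi$ from $\PC_I$ to polarized spaces and linear maps, such that:
\begin{enumerate}
\item $\Phi$ preserves the degrees of homogeneous maps;
\item $\Phi(f^*)=\Phi(f)^*$ for every $f$;
\item $\Phi(B\lambda)=0$ for all $B\in\PC_I$ and $\lambda\in\hg^*$.
\end{enumerate}
The basic examples are $H_z$, for $z\in W_I\bs W$, and $B\mapsto\ov B$. If $\Phi$ is a Lefschetz functor on $\PC_I$ and $p\in W_I\bs W/W_J$, then $\Phi(B_p\,-)$ is a Lefschetz functor on $\PC_J$. For an endomorphism $\xi$ of $B$ we often abbreviate $\Phi(\xi)$ to $\xi$.

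We say that $C$ \emph{acts on $\Phi$} if it acts on each $\Phi(B)$, and all the maps $\Phi(f)$ commute with the action. The pair $(\Phi,C)$ is a \emph{Hodge-Riemann functor of weight $n$} if
\[
(\Phi(B_y),C)\text{ satisfies }\HR_{n+\ell(y)}\quad\text{for all }y\in W_I\bs W.
\]

The theorem rests on two propositions. The first moves a weight onto a wall of the dominant chamber. It is a tautology for $I=\emptyset$, and so is not needed for Theorem \ref{thm:intro}.

\begin{prop}\label{prop:wall}
Let $\Phi$ be a Lefschetz functor on $\PC_I$. Suppose that $(\Phi(\Res_IB_x),\Res_I\gamma B_x)$ satisfies $\HR_{n+\ell(x)}$ for all $x\in W$ and $\gamma\in C_\emptyset$. Then $(\Phi(B_y),\rho B_y)$ satisfies $\HR_{n+\ell(y)}$ for all $y\in W_I\bs W$ and $\rho\in C_I$.
\end{prop}

\begin{cor}\label{cor:two}
Let $p\in W_I\bs W/W_J$, $y\in W_J\bs W$, $z\in W_I\bs W$ and $\rho\in C_J$. Then:
\begin{enumerate}
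\item $(H_z(B_pB_y),B_p\rho B_y)$ satisfies $\HR_{\ell(p)+\ell(y)-\ell(z)}$;
\item $(\ov{B_y},\rho B_y)$ satisfies $\HR_{\ell(y)}$.
\end{enumerate}
\end{cor}

\begin{proof}
We have $H_z(B_p\Res_JB_x)=H_{z_+}(B_{p_+}B_x)$ by \eqref{eq:Hhat}, and $\ell(p_+)-\ell(z_+)=\ell(p)-\ell(z)$. Also $\ov{\Res_JB_x}=\ov{B_x}$. By Theorem \ref{thm:EW}, Proposition \ref{prop:wall} therefore applies to the functors $H_z(B_p\,-)$ and $B\mapsto\ov B$ on $\PC_J$.
\end{proof}

Part (2) recovers \cite[Theorems 5.1 and 5.2]{Pat}. The second proposition adds a tensor factor, and is the heart of the paper. Its proof uses Corollary \ref{cor:two}(1).

\begin{prop}\label{prop:add}
Let $(\Phi,C)$ be a Hodge-Riemann functor of weight $n$ on $\PC_I$, and let $p\in W_I\bs W/W_J$. Let $(\eta,\rho)\in C\times C_J$ act on $\Phi(B_pB)$ by $\eta+\Phi(B_p\rho B)$. Then $(\Phi(B_p\,-),C\times C_J)$ is a Hodge-Riemann functor of weight $n+\ell(p)$ on $\PC_J$.
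\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming the two propositions]
By \eqref{eq:Hres} we may replace $B_{p_m}$ by $B_{p_m}\Res_{I_m}$, and so assume that $I_m=\emptyset$.

(1) The space $H_q(B_y)$ is zero for $y\ne q$, and is a positive definite line in degree zero for $y=q$. Hence $(H_q,\{0\})$ is a Hodge-Riemann functor of weight $-\ell(q)$ on $\PC_{I_0}$. Apply Proposition \ref{prop:add} successively to $p_1,\dots,p_{m-1}$, and evaluate the resulting functor on $B_{p_m}$.

(2) Put $\Phi(B)=\ov B$ and let $C_{I_0}$ act by left multiplication. For $\rho\in C_{I_0}$, Corollary \ref{cor:two}(2) says that $(\Phi,\{\rho\})$ is a Hodge-Riemann functor of weight $0$. By Proposition \ref{prop:add} with $B_p=R^{I_0}$, so is $(\Phi,\rho+C_{I_0})$. Any finite subset of $C_{I_0}$ lies in $\rho+C_{I_0}$ for a sufficiently small $\rho\in C_{I_0}$. Thus $(\Phi,C_{I_0})$ is a Hodge-Riemann functor of weight $0$, and we conclude as in (1).
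\end{proof}

\section{The proof}

\subsection{Hodge-Riemann, descent and hard Lefschetz}

We begin with linear algebra. An orthogonal direct sum of spaces on which $C$ acts satisfies $\HR_n$ if and only if every summand does. Multiplying a form by $(-1)^k$ turns $\HR_n$ into $\HR_{n+2k}$.

\begin{lem}\label{lem:tensor}
If $(V,L)$ satisfies $\HR_n$ and $(V',L')$ satisfies $\HR_{n'}$, then $(V\ot V',L\ot1+1\ot L')$ satisfies $\HR_{n+n'}$.
\end{lem}

\begin{proof}
By the primitive decomposition, $V$ is an orthogonal sum of spaces $H^\bullet(\mathbb P^d;\RM)(d)$. On each, $L$ is the hyperplane class and the form is $(-1)^{(n-d)/2}$ times the Poincar\'e pairing. The same holds for $V'$. The lemma is thus the classical statement for $\mathbb P^d\times\mathbb P^{d'}$.
\end{proof}

Suppose that $C$ acts on $V$, and let $\eta\in C$. Define
\[
V_\eta:=(V/\ker\eta)(-1),\qquad\langle\pi v,\pi v'\rangle:=\langle v,\eta v'\rangle,
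\]
where $\pi:V\to V_\eta$ is the projection. Then $V_\eta$ is a polarized space on which $C$ acts. The map $\pi$ has degree one, and $\pi^*\pi=\eta$.

\begin{lem}\label{lem:descent}
If $(V,C)$ satisfies $\HR_n$ and $\eta\in C$, then $(V_\eta,C)$ satisfies $\HR_{n-1}$.
\end{lem}

\begin{proof}
Let $d\ge0$. By hard Lefschetz $\eta$ is injective on $V^{-d-1}$, so $\pi:V^{-d-1}\to V_\eta^{-d}$ is bijective. For $v\in V^{-d-1}$ and any product $M$ of elements of $C$, we have $M\pi v=0$ if and only if $\eta Mv=0$. Moreover $\langle\pi v,M\pi v\rangle=\langle v,\eta Mv\rangle$. So the conditions on $V_\eta^{-d}$ for $L_0,\dots,L_d$ are exactly the conditions on $V^{-d-1}$ for $L_0,\dots,L_d,\eta$. In both cases the required sign is $(-1)^{(n-1-d)/2}$.
\end{proof}

The next lemma is the usual substitute for the weak Lefschetz theorem (compare \cite[Lemma 2.3]{EW14}).

\begin{lem}\label{lem:weak}
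Let $C$ act on $V$ and $U$, and suppose that $(U,C)$ satisfies $\HR_k$ for some $k$. Let $d\ge1$ and $L_1,\dots,L_d\in C$. Let $f:V\to U$ be a map of degree one, commuting with $C$, such that $f^*f=L_d$. If $v\in V^{-d}$ and $L_1\cdots L_dv=0$, then $fv=0$.
\end{lem}

\begin{proof}
The vector $fv\in U^{-(d-1)}$ is killed by $L_dL_1\cdots L_{d-1}$, and
\[
\langle fv,L_1\cdots L_{d-1}fv\rangle=\langle v,L_1\cdots L_dv\rangle=0 .
\]
By Hodge-Riemann for $U$, it is zero.
\end{proof}

\subsection{Signs via degeneration}

We use conservation of signs, as in \cite{dCM02,EW14}, in the following two forms.

\begin{lem}\label{lem:signs}
Let $V$ be a finite-dimensional graded vector space.
\begin{enumerate}
\item Consider a continuous family of polarizations of $V$, each with a self-adjoint operator of degree two. Hard Lefschetz is an open condition on the parameter. On a connected set of parameters where it holds, $\HR_n$ holds everywhere or nowhere.
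\item Let $V$ be polarized. If $(V,C)$ satisfies hard Lefschetz and $(V,L)$ satisfies $\HR_n$ for one $L\in C$, then $(V,C)$ satisfies $\HR_n$.
\end{enumerate}
\end{lem}

\begin{proof}
For (2), let $L_0,\dots,L_d\in C$. By hard Lefschetz in degrees $-d$ and $-d-2$, the map $L_0$ is injective on $V^{-d-2}$, and the form $\langle-,L_1\cdots L_d-\rangle$ is non-degenerate both on $V^{-d}$ and on $L_0V^{-d-2}$. The orthogonal complement of the latter is the kernel of $L_0\cdots L_d$. These kernels therefore form a vector bundle with a non-degenerate symmetric form over the connected set $C^{d+1}$. Its signature is constant, and can be read off at $(L,\dots,L)$. In (1) openness is clear, and the rest is the same argument with all $L_i$ equal.
\end{proof}

Now let $\Phi$ be a Lefschetz functor on $\PC_I$. Being additive and compatible with adjoints, it preserves orthogonal direct sums. Let $H$ be a polarized space and $B\in\PC_I$. For $h\in H$ define $i_h:B\to H\ot B$ by $b\mapsto h\ot b$. Since $i_h^*i_{h'}=\langle h,h'\rangle\id$, the map
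\begin{equation}\label{eq:pullout}
H\ot\Phi(B)\simto\Phi(H\ot B),\qquad h\ot v\mapsto\Phi(i_h)v,
\end{equation}
is an isometry. It is natural in $H$, and it identifies $1\ot\eta$ with $\eta$ for any natural endomorphism $\eta$ of $\Phi$. Taking $H$ to be a line in degree zero, we obtain:

\begin{lem}\label{lem:positive}
Let $C$ act on $\Phi$, and suppose that $(\Phi(B_w),C)$ satisfies $\HR_{n+\ell(w)}$ whenever $\ell(w)\le k$. If $G$ is $k$-positive, then $(\Phi(G),C)$ satisfies $\HR_{n+k}$. \qed
\end{lem}

For a general bimodule, $\Phi(B)$ can be deformed to a sum of tensor products:

\begin{lem}\label{lem:degenerate}
Let $\eta$ be a self-adjoint natural endomorphism of $\Phi$ of degree two. Let $\xi$ be a self-adjoint endomorphism of degree two of $B\in\PC_I$. There is a continuous family of polarizations and self-adjoint operators on a fixed graded vector space, with parameter $u\in[0,\infty)$, such that:
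\begin{enumerate}
\item for $u>0$ its member is isomorphic to $(\Phi(B),\eta+u^2\xi)$;
\item for $u=0$ its member is the orthogonal direct sum, over $w\in W_I\bs W$, of
\[
\big(H_w(B)\ot\Phi(B_w),\ H_w(\xi)\ot1+1\ot\eta\big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
For $u>0$ let $g_u$ be the automorphism of $\gr B$ which multiplies the $j$-th subquotient by $u^j$. Then $g_u^*=g_u^{-1}$. Let $f$ be an endomorphism of $\gr B$ of degree $e$. By \eqref{eq:filt}, its component $f_{kj}$ from the $j$-th to the $k$-th subquotient vanishes unless $k\le j+e$. The corresponding component of $u^eg_u^{-1}fg_u$ is $u^{j+e-k}f_{kj}$. Hence $u^eg_u^{-1}fg_u$ is a polynomial in $u$, with value $\gr f$ at $u=0$.

Split the perverse filtration, that is, choose $\sigma:\gr B\simto B$ with $\gr\sigma=\id$. Put $\sigma_u:=\sigma g_u$ and
\[
a_u:=\sigma_u^*\sigma_u=g_u^{-1}(\sigma^*\sigma)g_u,\qquad\xi_u:=u^2\sigma_u^{-1}\xi\sigma_u .
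\]
Both are polynomials in $u$. We have $a_0=(\gr\sigma)^*\gr\sigma=\id$ and $\xi_0=\gr\xi$.

Give $\Phi(\gr B)$ the form $\langle-,\Phi(a_u)-\rangle$ and the operator $\eta+\Phi(\xi_u)$. For $u>0$ the map $\Phi(\sigma_u)$ is an isometry onto $\Phi(B)$, and it commutes with $\eta$ by naturality. This proves (1). Part (2) follows from \eqref{eq:pullout}.
\end{proof}

\subsection{Factoring the Lefschetz operator}

For $I=\emptyset$, part (1) of the next proposition is \cite[Proposition 7.14]{Wil16}; see also \cite[Proposition 4.4]{EW21}. Part (2) is used only in \S\ref{sec:wall}, where it supplies the injectivity usually obtained from Rouquier complexes.

\begin{prop}\label{prop:factor}
Let $y\in W_I\bs W$, $x=y_-$ and $\rho\in C_I$. There exist an $(\ell(y)-1)$-positive bimodule $G\in\PC_I$, a map $\delta:B_y\to G$ of degree one, and a split injection $\kappa:B_y\to\Res_IB_x$ of degree zero, such that:
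\begin{enumerate}
\item $\delta^*\delta=\rho B_y-B_y(x^{-1}\rho)$;
\item for each $\lambda\in\hg^*$ there is a bimodule map $h:G\to\Res_IB_x$ with
\[
\lambda\,\kappa(b)-\kappa(b)\,(x^{-1}\lambda)=h\delta(b)\quad\text{for all }b\in B_y .
\]
\end{enumerate}
\end{prop}

\begin{proof}
We use induction on $\ell(y)$. If $\ell(y)=0$ then $B_y=\Res_I$, and we take $G=0$ and $\kappa=\id$. Otherwise write $x=x's$ with $s\in S$ and $x'<x$. Then $x'$ is minimal in $y':=W_Ix'$, and $y_+=y'_+s>y'_+$. Let $G',\delta',\kappa'$ be the data for $y'$, and put
\[
c:=(x'^{-1}\rho)(\alpha_s^\vee)=\rho(x'\alpha_s^\vee).
\]
The coroot $x'\alpha_s^\vee$ is positive, so $c\ge0$. If $c=0$ then $x'sx'^{-1}$ fixes $\rho$, and so lies in $W_I$. This gives $x\in W_Ix'$, contrary to the minimality of $x$. Hence $c>0$.

\emph{Construction of $\delta$.} Write $G'$ as an orthogonal sum $G^\uparrow\oplus G^\downarrow$, where $G^\uparrow$ collects the summands $B_w$ with $w_+s>w_+$ and $G^\downarrow$ collects the others. Let $\delta^\uparrow,\delta^\downarrow$ be the components of $\delta'$. By Lemma \ref{lem:base}(1) there is a map $\iota:B_y\to B_{y'}B_s$ of degree zero with $\iota^*\iota=\id$. Define three maps of degree one on $B_y$:
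\[
\phi^\uparrow:=(\delta^\uparrow B_s)\circ\iota,\qquad\phi^\downarrow:=(\delta^\downarrow B_s)\circ\iota,\qquad\psi:=(B_{y'}\theta)\circ\iota .
\]
We set
\[
G:=G^\uparrow B_s\oplus B_{y'},\qquad\delta:=(\phi^\uparrow,\sqrt c\,\psi).
\]
As $G^\uparrow$ is $(\ell(y)-2)$-positive, Lemma \ref{lem:base}(1) shows that $G$ is $(\ell(y)-1)$-positive.

\emph{Proof of (1).} Let $T:=\tau_{\le-1}(G^\downarrow B_s)$. By Lemma \ref{lem:base}(2), $G^\downarrow B_s/T\cong G^\downarrow(-1)$. Composing $\phi^\downarrow$ with the projection to this quotient gives a degree zero map $B_y\to G^\downarrow$. It vanishes by \eqref{eq:hom}, since $B_y$ is not a summand of $G^\downarrow$. So $\phi^\downarrow$ has image in $T$, which is isotropic by \eqref{eq:isotropic}. Thus $(\phi^\downarrow)^*\phi^\downarrow=0$, and
\[
\delta^*\delta=\iota^*\circ\big((\delta'^*\delta')B_s+c\,B_{y'}(\theta^*\theta)\big)\circ\iota .
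\]
By induction and \eqref{eq:theta}, the two terms in the middle are
\[
\rho B_{y'}B_s-B_{y'}(x'^{-1}\rho)B_s\qquad\text{and}\qquad B_{y'}(x'^{-1}\rho)B_s-B_{y'}B_s(x^{-1}\rho).
\]
Adding them and using $\iota^*\iota=\id$ gives (1).

\emph{Construction of $\kappa$.} Choose a decomposition $B_{x'}B_s=B_x\oplus E$, with projection $\varpi$ onto $B_x$, and put
\[
\kappa:=(\Res_I\varpi)\circ(\kappa'B_s)\circ\iota .
\]
The map $(\kappa'B_s)\circ\iota$ is a split injection of $B_y$ into $\Res_IB_x\oplus\Res_IE$. Because $\Hom(B_y,B_y)=\RM$, one of its two components is a split injection. Every summand $B_z$ of $E$ has $\ell(z)<\ell(y)$, so $H_y(\Res_IE)=0$ by Lemma \ref{lem:base}(3). The split component is therefore $\kappa$.

\emph{Proof of (2).} The maps $\phi^\uparrow$ and $\psi$ factor through $\delta$, because $c>0$. So does $\phi^\downarrow$: its image lies in $T$, the map $G^\downarrow\theta:T\to G^\downarrow$ is invertible by Lemma \ref{lem:base}(2), and $(G^\downarrow\theta)\circ\phi^\downarrow=\delta^\downarrow\circ\psi$. Hence $(\delta'B_s)\circ\iota$ factors through $\delta$.

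Given $\lambda$, put $\lambda'=x'^{-1}\lambda$, and let $h'$ be the map provided by (2) for $y'$. For $b_1\in B_{y'}$ and $b_2\in B_s$, equation \eqref{eq:theta} gives
\[
\lambda\kappa'(b_1)\ot b_2-\kappa'(b_1)\ot b_2\,(x^{-1}\lambda)=h'\delta'(b_1)\ot b_2+\lambda'(\alpha_s^\vee)\,\kappa'(b_1)\ot\theta^*\theta(b_2).
\]
So the left hand side of (2) is the map
\[
(\Res_I\varpi)\circ\Big((h'B_s)\circ(\delta'B_s)\circ\iota+\lambda'(\alpha_s^\vee)\,(\kappa'\ot\theta^*)\circ\psi\Big),
\]
and both terms factor through $\delta$.
\end{proof}

\subsection{Moving onto a wall}\label{sec:wall}

\begin{proof}[Proof of Proposition \ref{prop:wall}]
Fix $\rho\in C_I$ and $\gamma\in C_\emptyset$. Left multiplication by $\rho$ is a self-adjoint natural endomorphism of $\Phi$. We use induction on $\ell(y)$. Put $x=y_-$ and $B=\Res_IB_x$, and take $G,\delta,\kappa$ from Proposition \ref{prop:factor}.

We first prove hard Lefschetz. Suppose that $d\ge1$, $v\in\Phi(B_y)^{-d}$ and $\rho^dv=0$. By induction and Lemma \ref{lem:positive}, $(\Phi(G),\rho)$ satisfies $\HR_{n+\ell(y)-1}$. Since $\Phi$ kills right multiplication by weights, $\Phi(\delta)^*\Phi(\delta)=\rho$. Lemma \ref{lem:weak} gives $\Phi(\delta)v=0$. Proposition \ref{prop:factor}(2) with $\lambda=\gamma$ now shows that $\gamma$ kills $\Phi(\kappa)v\in\Phi(B)^{-d}$. By hypothesis $\gamma$ is injective in negative degrees, so $\Phi(\kappa)v=0$. As $\kappa$ is split, $v=0$.

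For the signs, apply Lemma \ref{lem:degenerate} to $B$, with $\eta=\rho$ and $\xi=\Res_I\gamma B_x$. For $u>0$ the weight $\rho+u^2\gamma$ is dominant regular, so the member of the family satisfies $\HR_{n+\ell(y)}$ by hypothesis. The member at $u=0$ is described by Lemma \ref{lem:base}(3). It is the orthogonal sum of $(\Phi(B_y),\rho)$ and of spaces $H_w(B)\ot\Phi(B_w)$ with $\ell(w)<\ell(y)$. We have just proved hard Lefschetz for the first summand. For the others it follows from Lemma \ref{lem:base}(3), induction and Lemma \ref{lem:tensor}. By Lemma \ref{lem:signs}(1), the member at $u=0$ satisfies $\HR_{n+\ell(y)}$. Hence so does its summand $(\Phi(B_y),\rho)$.
\end{proof}

In particular Corollary \ref{cor:two} is now available.

\subsection{Adding a factor}

Let $(\Phi,C)$ be a Hodge-Riemann functor of weight $n$, and let $\eta\in C$. Define
\[
\Phi_\eta(B):=\Phi(B)_\eta .
\]
Each $\Phi(f)$ commutes with $\eta$, and so descends to these quotients. Adjoints are preserved, because $\langle\Phi(f)v,\eta v'\rangle=\langle v,\eta\Phi(f^*)v'\rangle$. Thus $\Phi_\eta$ is a Lefschetz functor on which $C$ acts. Applying Lemma \ref{lem:descent} to each $\Phi(B_y)$, we find that
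\begin{equation}\label{eq:closed}
(\Phi_\eta,C)\text{ is a Hodge-Riemann functor of weight }n-1 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:add}]
Fix $p$ and $C$. Given a Hodge-Riemann functor $(\Phi,C)$ of weight $n$ and a coset $y\in W_J\bs W$, put
\[
V:=\Phi(B_pB_y),\qquad N:=n+\ell(p)+\ell(y).
\]
We write $\eta+\rho$ for the action of $(\eta,\rho)\in C\times C_J$. We show that $(V,C\times C_J)$ satisfies $\HR_N$, for all $\Phi$, $n$ and $y$ at once. The induction is on $\ell(y)$, and for fixed $\ell(y)$ on $\dim V$. We may assume that $V\ne0$.

\emph{Step 1: for each $(\eta,\rho)\in C\times C_J$, the pair $(V,\eta+t\rho)$ satisfies $\HR_N$ for all sufficiently small $t>0$.}

Apply Lemma \ref{lem:degenerate} with $B=B_pB_y$ and $\xi=B_p\rho B_y$. By Corollary \ref{cor:two}(1), $(H_w(B),\xi)$ satisfies $\HR_{\ell(p)+\ell(y)-\ell(w)}$. By assumption, $(\Phi(B_w),\eta)$ satisfies $\HR_{n+\ell(w)}$. By Lemma \ref{lem:tensor} the member at $u=0$ satisfies $\HR_N$, and Lemma \ref{lem:signs}(1) gives the claim.

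\emph{Step 2: $(V,C\times C_J)$ satisfies hard Lefschetz.}

Let $d\ge1$, let $L_1,\dots,L_d\in C\times C_J$, and suppose that $L_1\cdots L_d$ kills $v\in V^{-d}$. Write $L_d=(\eta,\rho)$. Let $\delta:B_y\to G$ be given by Proposition \ref{prop:factor} for this $\rho$. Consider the degree one map
\[
f:=\big(\pi,\Phi(B_p\delta)\big):V\longrightarrow U:=\Phi_\eta(B_pB_y)\oplus\Phi(B_pG).
\]
It commutes with $C\times C_J$. This is clear for $\pi$. For $\Phi(B_p\delta)$ it holds because $C$ acts naturally and $\delta$ is left $R^J$-linear. Since $\Phi$ kills right multiplication by weights,
\begin{equation}\label{eq:twoparts}
\pi^*\pi=\eta,\qquad\Phi(B_p\delta)^*\,\Phi(B_p\delta)=\rho ,
\end{equation}
and so $f^*f=L_d$.

We claim that both summands of $U$ satisfy $\HR_{N-1}$ with respect to $C\times C_J$. The operator $\eta$ is nilpotent and $V\ne0$, so the first summand has smaller dimension than $V$. By \eqref{eq:closed} it is covered by the induction on dimension. For the second summand, the induction on length shows that $\Phi(B_pB_w)$ satisfies $\HR_{n+\ell(p)+\ell(w)}$ whenever $\ell(w)<\ell(y)$. As $G$ is $(\ell(y)-1)$-positive, the claim follows from Lemma \ref{lem:positive} for the functor $\Phi(B_p\,-)$.

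Lemma \ref{lem:weak} now gives $fv=0$. By \eqref{eq:twoparts}, $\eta v$ and $\rho v$ vanish separately. Hence $(\eta+t\rho)v=0$ for every $t$. For small $t>0$ this operator is injective in negative degrees, by Step 1. Thus $v=0$.

Finally, $C\times C_J$ is convex and contains the elements $(\eta,t\rho)$ of Step 1. By Step 2 and Lemma \ref{lem:signs}(2), $(V,C\times C_J)$ satisfies $\HR_N$.
\end{proof}

By \S\ref{sec:structure}, this completes the proof of Theorem \ref{thm:main}, and hence of Theorem \ref{thm:intro}.

\section{Unimodality and log-concavity}

\begin{proof}[Proof of Corollary \ref{cor:unimodal}]
The elements $x$ and $y$ are maximal in $p=xW_I$ and $p'=W_Iy$. By \eqref{eq:hat},
\[
B_xB_y\cong B_p\,\Res_I\,\Ind_I\,B_{p'} .
\]
The $R^I$-bimodule $\Res_I\Ind_I=R(\ell(w_I))$ is a direct sum of shifts of $R^I$, with graded multiplicity $\pi_I$. Therefore
\[
\mu_{x,y}^z/\pi_I=\sum_j\dim H_z^j(B_pB_{p'})\,v^{-j}.
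\]
By Theorem \ref{thm:main}(1), any $\rho\in C_I$ satisfies hard Lefschetz on $H_z(B_pB_{p'})$. So the right hand side is $\sum_{d\ge0}a_d[d+1]$, where $a_d$ is the dimension of the primitive subspace in degree $-d$.
\end{proof}

\begin{remark}
Unimodality does not pass to quotients in general: $[4]/[2]=v^{-2}+v^2$. The corollary is thus not a formal consequence of the unimodality of $\mu_{x,y}^z$.
\end{remark}

The mixed relations yield inequalities which can be stated without bimodules. Let $s_1,\dots,s_m$ be any word in $S$. Let $\lambda_1,\dots,\lambda_m\in\hg^*$ be dominant, that is, non-negative on all simple coroots. For $k\in\ZM_{\ge0}^m$ with $\sum k_i=m$, define the real number
\[
D(k):=\partial_{s_m}\Big(\lambda_m^{k_m}\cdots\partial_{s_2}\big(\lambda_2^{k_2}\,\partial_{s_1}(\lambda_1^{k_1})\big)\cdots\Big).
\]
Let $e_1,\dots,e_m$ be the standard basis of $\ZM^m$.

\begin{cor}
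We have $D(k)\ge0$. If $i\ne j$ and $k_i,k_j\ge1$, then
\[
D(k)^2\ge D(k+e_i-e_j)\,D(k-e_i+e_j).
\]
\end{cor}

\begin{proof}
Up to a shift by $m$, the space $\ov{B_{s_1}\cdots B_{s_m}}$ is the commutative graded ring
\[
Q=R\ot_{R^{s_1}}R\ot_{R^{s_2}}\dots\ot_{R^{s_{m-1}}}R\ot_{R^{s_m}}\RM .
\]
By \eqref{eq:induced} its form is $\langle a,b\rangle=\int ab$, where $\int f_1\ot\dots\ot f_m\ot1$ is the constant term of $\partial_{s_m}(f_m\cdots\partial_{s_2}(f_2\,\partial_{s_1}(f_1))\cdots)$. Let $\Lambda_i\in Q^2$ be the class of $\lambda_i$ in the $i$-th tensor factor. Then $D(k)=\int\Lambda_1^{k_1}\cdots\Lambda_m^{k_m}$.

Let $L_1,\dots,L_m$ lie in the image of $(C_\emptyset)^m$ in $Q^2$. Theorem \ref{thm:main}(2) with $d=m$ gives $\int L_1\cdots L_m>0$. Suppose that $m\ge2$, and put $M=L_3\cdots L_m$. The case $d=m-2$ says that the form $\int abM$ on $Q^2$ is negative definite on the orthogonal complement of $L_1$. It is positive on $L_1$, and so
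\[
\Big(\int L_1L_2M\Big)^2\ge\int L_1^2M\cdot\int L_2^2M .
\]
Each $\Lambda_i$ is a limit of such classes, and both assertions follow by continuity.
\end{proof}

For a Weyl group these are the Khovanskii-Teissier inequalities on a Bott-Samelson variety. The corollary shows that they hold for every Coxeter group.

\end{document}
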